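\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BP}{\mathbb P}
\nc{\BQ}{\mathbb Q}\nc{\BZ}{\mathbb Z}
\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}\nc{\CL}{\mathcal L}
\nc{\CM}{\mathcal M}\nc{\CO}{\mathcal O}
\nc{\fa}{\mathfrak a}\nc{\fg}{\mathfrak g}\nc{\fq}{\mathfrak q}
\nc{\bS}{\mathbf S}\nc{\hS}{\widehat{\mathbf S}}\nc{\bD}{\mathbf D}
\nc{\bI}{\mathbf I}\nc{\bP}{\mathbf P}
\nc{\sn}{\mathsf n}\nc{\sv}{\mathsf v}\nc{\sy}{\mathsf y}
\nc{\aff}{{\on{aff}}}\nc{\IC}{\on{IC}}\nc{\SL}{\on{SL}}\nc{\ob}{\on{ob}}
\nc{\Lpos}{\Lambda^{\on{pos}}_\aff}
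\nc{\oZ}{\mathring Z}\nc{\oX}{\mathring X}
\nc{\GZ}{\overline{\mathcal GZ}{}}
\nc{\bF}{\overline{\mathcal F}}
\nc{\ca}{\check\alpha}\nc{\cg}{\check\gamma}\nc{\co}{\check\omega}
\nc{\la}{\langle}\nc{\ra}{\rangle}

\begin{document}
\title[Convolution with affine Zastava]{Convolution with affine Zastava:
the Braverman--Finkelberg conjecture in all affine types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Braverman and Finkelberg constructed a morphism to the affine Zastava space
from a partial compactification of the moduli space of parabolic $G$-bundles
on a Kleinian blowup of the plane. They conjectured that it is semismall, and
that the direct image of the IC sheaf is governed by the weight multiplicities
of an integrable module over the dual affine algebra. We prove this for every
$G$ and every level, and we extend the statement to all degrees, all dominant
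highest weights and the twisted affine algebras. We also prove their conjecture
on repellents.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The finite-dimensional case}
Let $G$ be an almost simple complex group with Lie algebra $\fg$, and let
$T\subset B$ be a maximal torus and a Borel subgroup. For a sum $\alpha$ of
positive coroots, the Zastava space $Z^\alpha$ parametrizes the based quasi-maps
of degree $\alpha$ from $\BP^1$ to $G/B$. Adding a defect $\beta$ at the point
$0$ gives a closed embedding $i^\alpha_\beta:Z^{\alpha-\beta}\to Z^\alpha$.
If one allows a Hecke modification at $0$ bounded by a dominant coweight
$\lambda$, one obtains a proper morphism $\phi:\GZ^{\lambda,\alpha}\to Z^\alpha$.
By \cite[Theorem~13.2]{FM} and \cite[Theorem~3.1.4]{BG},
\begin{equation}\label{E:main}
\phi_*\IC\simeq\bigoplus_{0\le\beta\le\alpha}
i^\alpha_{\beta*}\IC(Z^{\alpha-\beta})\otimes L^\lambda(\lambda-\beta).
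\end{equation}
Here $L^\lambda(\mu)$ is the $\mu$-weight space of the irreducible module of
highest weight $\lambda$ over the Langlands dual Lie algebra. Thus
\eqref{E:main} expresses the fiber functor of the geometric Satake equivalence
in terms that still make sense for loop groups.

\subsection{Affine algebras}
Let $\sigma$ be a pinned automorphism of $G$ of order $r\in\{1,2,3\}$. If $r>1$
we take $G$ adjoint. The group $\Gamma_r$ of $r$-th roots of unity acts on $G$
through $\sigma$, and on a variable $t$ by multiplication. Let $\fg_\aff$ be
the affine Kac--Moody algebra with loop algebra $\fg[t^{\pm1}]^{\Gamma_r}$.
Every affine algebra arises in this way \cite[Chapters~7,~8]{Kac}, and $r=1$ is
the untwisted case. We write $\ca_i$ and $\alpha_i$, $i\in I_\aff$, for the
simple roots and simple coroots, and $W_\aff$ for the Weyl group. We put
$\Lpos=\bigoplus\BZ_{\ge0}\alpha_i$ and $|\sum a_i\alpha_i|=\sum a_i$.

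The roots are characters of $\widehat T=\mathbb G_m\times T^\sigma$, where the
first factor rotates the loop. A \emph{coweight} $\nu$ is an element of the
Cartan subalgebra whose class modulo the center is a cocharacter $(k,\bar\nu)$
of $\widehat T$. The integer $k$ is its \emph{level}. For dominant $\lambda$,
we now denote by $L^\lambda$ the integrable $\fg^\vee_\aff$-module of highest
weight $\lambda$. When $G$ is adjoint, the numbers $\la\lambda,\ca_i\ra$ can be
arbitrary nonnegative integers.

\subsection{The conjecture}
For $\alpha\in\Lpos$, the affine Zastava space $Z^\alpha$ of \cite{BFG} is a
closure of a moduli space $\oZ^\alpha$ of framed $G$-bundles on a surface with a
$B$-reduction along a line. For $\lambda$ of level $k>0$, Braverman and
Finkelberg \cite{BF3} consider the similar moduli space $\oX^{\lambda,\alpha}$
on the blowup of the ideal $(z^k,t)$. They define $\GZ^{\lambda,\alpha}$ as its
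closure in a quiver variety. Their Conjectures~4.10 and~5.2 predict that
$\phi:\GZ^{\lambda,\alpha}\to Z^\alpha$ is birational and stratified semismall,
and that $\IC(Z^{\alpha-\beta})$ occurs in $\phi_*\IC$ as in \eqref{E:main}.
These conjectures are stated for $r=1$, for simply connected $G$, and for
$\lambda-\alpha=(k,0,0)$.

In Section~\ref{S:space} we define a normal variety $X^{\lambda,\alpha}$ over
$Z^\alpha$ without any of these restrictions. Our main result is the following.

\begin{Thm}\label{T:main}
Let $\fg_\aff$ be any affine Kac--Moody algebra, let $\lambda$ be a dominant
coweight of positive level, and let $\alpha\in\Lpos$.
\begin{enumerate}
\item[(a)] The variety $X^{\lambda,\alpha}$ has an analytically locally trivial
stratification with open stratum $\oX^{\lambda,\alpha}$. The morphism
$\phi:X^{\lambda,\alpha}\to Z^\alpha$ is projective, birational and stratified
semismall.
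\item[(b)] The decomposition \eqref{E:main} holds for
$\phi_*\IC(X^{\lambda,\alpha})$.
\item[(c)] If $r=1$ and $G\subset\SL(N)$, then $X^{\lambda,\alpha}$ is the
normalization of the closure of $\oX^{\lambda,\alpha}$ in the quiver variety
of \cite{BF3}.
\end{enumerate}
\end{Thm}

The direct image under a normalization morphism takes $\IC$ to $\IC$. Hence
Theorem~\ref{T:main} proves Conjectures~4.10 and~5.2 of \cite{BF3}, with the
stratification taken on the normalization; see \S\ref{SS:conj}. We do not claim
that $\GZ^{\lambda,\alpha}$ is itself normal. In Proposition~\ref{P:repel} we
also prove the description of the central fiber conjectured in
\cite[\S5.3]{BF3}.

\subsection{Related work}
By Braverman and Kazhdan \cite[\S8]{BK}, the points of $\oX^{\lambda,\alpha}$ in
the central fiber of $\phi$ form the intersection of a spherical orbit and a
semiinfinite orbit in the double affine Grassmannian. Such intersections were
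studied through paths by Gaussent and Rousseau \cite{GR}, and counted over
finite fields by Braverman, Kazhdan and Patnaik \cite{BKP}. Bouthier and
Vasserot \cite{BV} found their dimension and the number of their
top-dimensional components, and deduced an abelian Satake equivalence for
sheaves on a prestack. Our Theorem~\ref{T:count} is this known count, in the
language of bundles. We prove it in the form we need by the recursion
of \cite{BKP}.

In affine type $A$, Nakajima \cite{Na} realized the weight spaces by hyperbolic
restriction on bow varieties. For torsion free sheaves on an ordinary blowup,
Jiang, Li and Zhao \cite{JLZ} constructed a level one action of an affine
algebra. As far as we know, none of these works determines $\phi_*\IC$.

\subsection{Plan of the proof}
The main difficulty is the boundary
$X^{\lambda,\alpha}\setminus\oX^{\lambda,\alpha}$, which is defined by taking a
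closure. We have no resolution and no local equations at our disposal. We use
only that the universal bundle extends over the boundary away from finitely many
points of the surface, and that a boundary point is determined, up to finitely
many choices, by these points and the limiting bundle. From this we construct
enough vector fields to prove that $X^{\lambda,\alpha}$ is locally a product
along strata of the expected dimension (Theorem~\ref{T:strata}). Semismallness
then becomes a dimension count. A weight argument shows that the boundary has
no effect on the multiplicities.

\subsection{Structure of the paper}
Section~\ref{S:bundles} introduces parabolic bundles on the blowup and their
discrete invariants. In Section~\ref{S:count} we count the bundles that are
trivial off the exceptional curve. The space $X^{\lambda,\alpha}$ is constructed
in Section~\ref{S:space} and stratified in Section~\ref{S:strata}. Parts (a) and
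(b) of Theorem~\ref{T:main} are proved in Section~\ref{S:image}.
Section~\ref{S:quiver} contains part (c) and the result on repellents.

\section{Parabolic bundles on the Kleinian blowup}\label{S:bundles}

\subsection{The surfaces}\label{SS:surfaces}
Let $\bS=\BP^1\times\BP^1$ with coordinates $z,t$. Put
$\bD=\{z=\infty\}\cup\{t=\infty\}$ and $\ell=\{t=0\}$. Fix $k>0$. Let
$p:\hS\to\bS$ be the blowup of the ideal $(z^k,t)$, regarded as a smooth
orbifold. The preimage of $\BA^2$ is covered by two charts:
$$U^1=\on{Spec}\BC[z,w],\quad t=wz^k;\qquad
U^2=[\on{Spec}\BC[u,v]/\Gamma_k],\quad z=uv,\ t=v^k.$$
The exceptional curve $E$ is $\{z=0\}$ in $U^1$ and $\{v=0\}$ in $U^2$. We use
the letters $\bD$ and $\ell$ for the proper transforms too. We put
$0_E=E\cap\ell$ and $o=\{u=v=0\}$.

The group $\Gamma_r$ acts on both surfaces, and it acts freely on
$\hS\setminus(\bD\cup\ell\cup o)$. \emph{All bundles, reductions and
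isomorphisms are $\Gamma_r$-equivariant, all vector fields are invariant, and
coherent cohomology means its invariant part.}

We fix a faithful representation $V$ of $G$ and use two forms of Hartogs'
theorem. First, on a normal scheme or orbifold, isomorphisms of $G$-bundles
extend across closed subsets of codimension $\ge2$. So a bundle $\CF$ given off
such a subset has a largest domain of definition. Since $\on{GL}(V)/G$ is
affine, this domain is the locus where the reflexive extension of the vector
bundle $V_\CF$ is locally free. Second, on a smooth surface over a field,
$G$-bundles extend across points \cite[Theorem~6.13]{CS}.

\subsection{Parabolic bundles}\label{SS:parabolic}
A \emph{parabolic bundle} on $\bS$ or $\hS$ is a $G$-bundle $\CF$ with a
trivialization along $\bD$ (the framing) and a $B$-reduction along $\ell$ which
is the standard one at $\ell\cap\bD$. Let $\fa(\CF)\subset\fg_\CF$ be the
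locally free sheaf of infinitesimal automorphisms that preserve both structures.

Consider the lines $t=c$ on which $\CF$ is trivial. On their union, the framing
at $z=\infty$ extends to a unique \emph{horizontal trivialization}. In the same
way the lines $z=c$ give the \emph{vertical trivialization}. (On $\hS$ we
exclude $c=0$.) Triviality on a line is an open condition, and it holds for
$c=\infty$. Thus both trivializations exist near the corresponding line at
infinity, for any family over a base $S$ that is defined near $S\times\bD$.

On a general horizontal line, $\fa(\CF)$ and its Serre dual are sums of copies
of $\CO(-1)$. Hence
\begin{equation}\label{E:vanish}
H^0(\fa(\CF))=H^2(\fa(\CF))=0.
\end{equation}

\begin{Lem}\label{L:rigid}
Let $S$ be normal. Consider two families of parabolic bundles, each defined on
an open neighborhood of $S\times\bD$. An isomorphism between them over a dense
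open subset of $S$ is unique, and it extends to the intersection of their
domains.
\end{Lem}

\begin{proof}
The isomorphism matches the horizontal trivializations. This determines it, and
extends it to an open set that is dense in every fiber over $S$. It is then
defined off codimension $2$, and Hartogs' theorem applies.
\end{proof}

By Lemma~\ref{L:rigid} and \eqref{E:vanish}, the moduli stack of parabolic
bundles is a smooth separated algebraic space, locally of finite type. Its
tangent space at $\CF$ is $H^1(\fa(\CF))$.

\subsection{Changing the reduction}\label{SS:Pi}
Let $\bI\subset G[[t]]^{\Gamma_r}$ be the Iwahori subgroup, and let
$\bP_i\supset\bI$, $i\in I_\aff$, be the minimal parahoric subgroups. A
parabolic bundle is a framed bundle off $\ell$ with an $\bI$-structure along
$\ell$. Enlarging $\bI$ to $\bP_i$ gives the \emph{underlying $\bP_i$-bundle}.
With it we associate a $\BP^1$-bundle $\BP_i(\CF)\to\ell$ with fiber
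$\bP_i/\bI$. The $\bI$-structure is a section of $\BP_i(\CF)$.

A character $\co=(m,\bar\omega)$ of $\widehat T$ defines a line bundle
$\CL_{\co}$ on $\ell$. It is the $m$-th power of the conormal bundle, tensored
with the line bundle attached to the reduction and to $\bar\omega$. The normal
bundle of the above section is $\CL_{-\ca_i}$. Let $\fa_i(\CF)\supset\fa(\CF)$
be the sheaf of framed infinitesimal automorphisms of the $\bP_i$-bundle. The
quotient $\fa_i(\CF)/\fa(\CF)$ is $\CL_{-\ca_i}(-\ell\cap\bD)$, so
\begin{equation}\label{E:ai}
\chi(\fa_i(\CF))=\chi(\fa(\CF))-\deg\CL_{\ca_i}.
\end{equation}
If $\la\alpha_i,\co\ra=0$, then $\deg\CL_{\co}$ depends only on the
$\bP_i$-bundle.

\subsection{Split bundles}\label{SS:split}
For a coweight $\nu$ of level $k$, let $\CF_\nu$ be the parabolic bundle on
$\hS$ induced from $\CO(E)$ by $\bar\nu$. It is trivialized off $E$. Let
$x_{\cg}$ run through a weight basis of $\fg[t^{\pm1}]^{\Gamma_r}$. As a
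rational section of $\fa(\CF_\nu)$, the monomial $z^jx_{\cg}$ has order
$j+\la\nu,\cg\ra$ along $E$. It is regular along $\ell$ iff $\cg\ge0$, and it is
regular along $\{u=0\}$ iff $j\ge0$.

Let $\lambda$ be dominant. A monomial with $\cg<0$ and $j<0$ has negative order
along $E$, and a monomial with $\cg\ge0$ and $j\ge0$ has nonnegative order. The
\v Cech complex of the cover $U^1,U^2$ therefore gives
\begin{equation}\label{E:split}
H^1\bigl(E,\fa(\CF_\lambda)(-nE)|_E\bigr)=0\quad(n\ge0),\qquad
Rp_*\fa(\CF_\lambda)=\fa(\CF_{\rm triv}),
\end{equation}
where $\CF_{\rm triv}$ is the trivial parabolic bundle on $\bS$. In particular
$\chi(\fa(\CF_\lambda))=0$.

The cocharacter $\lambda$ has nonnegative weights on $\on{Lie}\bI$. So if
$g(z,t)$ is an automorphism of $\CF_{\rm triv}$ on the formal neighborhood of
the origin, over any base ring, then
$z^{\bar\lambda}g(z,wz^k)z^{-\bar\lambda}$ is regular along $E$. In other words,
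\begin{equation}\label{E:lift}
\text{every such $g$ lifts to an automorphism of $\CF_\lambda$ near $E$.}
\end{equation}

\begin{Lem}\label{L:type}
\begin{enumerate}
\item[(a)] The restriction of a parabolic bundle to $E$, with its reduction at
$0_E$, is isomorphic to $\CF_\nu|_E$ for a coweight $\nu$ of level $k$, unique
modulo the center.
\item[(b)] In a family, $\nu$ is constructible and its $W_\aff$-orbit is locally
constant.
\item[(c)] Let $\la\nu,\ca_i\ra>0$. Each point in the fiber of $\BP_i(\CF_\nu)$
over $0_E$ defines a bundle on $E$ with an $\bI$-structure at $0_E$. One point
gives $\CF_{s_i\nu}|_E$, and all the others give $\CF_\nu|_E$.
\end{enumerate}
\end{Lem}

\begin{proof}
This is the Birkhoff decomposition. A generator of the stabilizer $\Gamma_{kr}$
of $o$ acts on the fiber by an element of $G\sigma$ of finite order, and such an
element is conjugate into $T^\sigma\sigma$. So the fiber at $o$ is that of some
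$\CF_\lambda$ with $\lambda$ dominant, and it is locally constant in families.
The bundles on $E$ with this fiber are induced from torsors under a parahoric
group scheme on the coarse curve. By \cite[Proposition~1.1]{HNY} they are
obtained, smooth locally in families, by regluing $\CF_\lambda|_E$ at $0_E$ with
an element of the loop group. By the same proposition, the loop group is the
disjoint union of the cells $\bI^-y\bI$, with $y$ in the extended affine Weyl
group.

The opposite Iwahori group $\bI^-$ acts on $\CF_\lambda|_{E\setminus0_E}$, so
the cell of $y$ gives $\CF_{y^{-1}\lambda}|_E$. The components of the loop group
correspond to the cosets of $W_\aff$. This proves existence in (a), and it
proves (b) once $\nu$ is unique. Now $T^\sigma$ is a maximal torus of
$\on{Aut}(\CF_\nu|_E)$, and its centralizer in $G$ is $T$. So an isomorphism
$\CF_\nu|_E\simeq\CF_{\nu'}|_E$ can be chosen to normalize $T$. It preserves the
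reduction, so it is an isomorphism of $T$-bundles, and $\bar\nu=\bar\nu'$.

In (c), the two $T^\sigma$-fixed points give $\nu$ and $s_i\nu$. The
automorphisms $\exp(cz^{\la\nu,\ca_i\ra}x_{-\ca_i})$, $c\in\BC$, of the
$\bP_i$-bundle act transitively on the complement of the second point.
\end{proof}

\subsection{Type and degree}\label{SS:degree}
The parabolic bundles on $\bS$ are the based maps from $\BP^1$ to the Kashiwara
flag scheme of $\fg_\aff$. Those of degree $\alpha\in\Lpos$ form a smooth
connected variety $\oZ^\alpha$ of dimension $2|\alpha|$ \cite[\S\S2,~9]{BFG}.
For them $\deg\CL_{\co}=-\la\alpha,\co\ra$.

Let $\CF$ be a parabolic bundle on $\hS$, and let $\lambda$ be dominant. We say
that $\CF$ has \emph{type} $\lambda$ if the coweight $\nu$ of
Lemma~\ref{L:type} can be chosen in $W_\aff\lambda$. Such a choice is unique.
The \emph{degree} of $\CF$ is then the unique $\alpha\in\bigoplus\BQ\alpha_i$
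with
\begin{equation}\label{E:degree}
\deg\CL_{\co}=\la\lambda-\alpha,\co\ra\ \text{ for all }\co,\qquad
\chi(\fa(\CF))=-2|\alpha|.
\end{equation}
Indeed, the first condition is solvable because $\ell^2=-k$, and it determines
$\alpha$ modulo the center. The second condition fixes the central component.
Type and degree are locally constant in families. We obtain a smooth moduli
space $\oX^{\lambda,\alpha}$ of pure dimension $2|\alpha|$. The bundle
$\CF_\lambda$ has degree $0$.

The \emph{blowdown} $\bF$ is the extension of $\CF|_{\hS\setminus E}$ to $\bS$.
The differences
\begin{equation}\label{E:local}
\chi(\fa(\CF))-\chi(\fa(\bF)),\qquad\deg\CL_{\co}(\CF)-\deg\CL_{\co}(\bF)
\end{equation}
are alternating sums of lengths of sheaves supported at the origin. They depend
only on the restriction of $\CF$ to the formal neighborhood of $E$. The same is
true for $\bP_i$-bundles, with $\fa_i$ in place of $\fa$ and with
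$\la\alpha_i,\co\ra=0$.

\section{Modifications along the exceptional curve}\label{S:count}

\subsection{The sets $\CM^\lambda_\beta$}\label{SS:M}
Let $\CM$ be the set of parabolic bundles on $\hS$ with trivial blowdown, and
put $\CM^\lambda_\beta=\CM\cap\oX^{\lambda,\beta}$. By Hartogs' theorem, a point
of $\CM$ is the same as an extension of the trivial bundle across the generic
point of $E$. The group $G(\BC[[z,t]][t^{-1}])^{\Gamma_r}$ acts on $\CM$ by
changing the trivialization.

We regard $\CM$ as a countable union of varieties. All maps in this section are
piecewise algebraic, as one sees by applying Hartogs' theorem over the generic
point of a family.

Let $\bF\in\oZ^\gamma$, and trivialize it, with its reduction, on the formal
neighborhood of the origin. Gluing, together with the locality of
\eqref{E:local}, gives a bijection
\begin{equation}\label{E:glue}
\CM^\lambda_\beta\simeq
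\{\CF\in\oX^{\lambda,\gamma+\beta}\text{ with blowdown }\bF\}.
\end{equation}

\begin{Thm}[cf.~\cite{GR,BKP,BV}]\label{T:count}
The set $\CM^\lambda_\beta$ is empty unless $\lambda-\beta$ is a weight of
$L^\lambda$. Its dimension is at most $|\beta|$. It has exactly
$\dim L^\lambda(\lambda-\beta)$ irreducible components of dimension $|\beta|$.
\end{Thm}

We prove this in \S\S\ref{SS:base}--\ref{SS:demazure}. For
$\nu\in W_\aff\lambda$, let $\CM^{(\nu)}\subset\CM$ be the locus where
$\CF|_E\simeq\CF_\nu|_E$. Write $[Y]$ for the virtual Poincar\'e polynomial of
$Y$, with $[\BA^1]=q$. Its leading term is $q^{\dim Y}$ times the number of
top-dimensional components. We shall see by induction that $\CM^{(\nu)}$ is of
finite type, and we shall compute
$$J_\nu=\sum_\beta[\CM^{(\nu)}\cap\CM^\lambda_\beta]\,
q^{-|\beta|}e^{\lambda-\beta}.$$

\subsection{The dominant case}\label{SS:base}
Let $\CF\in\CM^{(\lambda)}$. By \eqref{E:split}, an isomorphism
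$\CF|_E\simeq\CF_\lambda|_E$ extends to the formal neighborhood of $E$. By
Grothendieck's existence theorem it is defined on the preimage of
$\on{Spec}\BC[[z,t]]$. Off $E$ it is an automorphism of the trivial parabolic
bundle, and this automorphism extends across the origin. By \eqref{E:lift},
$\CF=\CF_\lambda$ as a point of $\CM$. Hence $J_\lambda=e^\lambda$.

\subsection{A tree}\label{SS:tree}
Suppose that $\CM^{(\nu)}$ is of finite type and that $\la\nu,\ca_i\ra>0$. Let
$$\partial_if=\frac{f-e^{-\alpha_i}s_if}{1-e^{-\alpha_i}},\qquad
\mathcal D_if=\partial_i\bigl((1-q^{-1}e^{-\alpha_i})f\bigr).$$
We claim that $\CM^{(s_i\nu)}$ is of finite type and that
\begin{equation}\label{E:rec}
J_\nu+J_{s_i\nu}=\mathcal D_iJ_\nu.
\end{equation}

The group $K=\SL_2(\BC[[z]])$ acts on $\CM$ through the root homomorphism of
$\ca_i$. This action does not change the isomorphism class of the underlying
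$\bP_i$-bundle on the formal neighborhood of $E$. By Lemma~\ref{L:type}(c), $K$
preserves $\CM'=\CM^{(\nu)}\cup\CM^{(s_i\nu)}$. For $\CF$ of degree $\beta$ put
$\mu=\lambda-\beta$. By \eqref{E:ai} and the end of \S\ref{SS:degree}, the
number $2|\beta|+\la\mu,\ca_i\ra$ is constant on $K$-orbits. So are the numbers
$\la\mu,\co\ra$ with $\la\alpha_i,\co\ra=0$. Together they determine $\mu$
modulo $\alpha_i$. Hence the $s_i$-invariant element
$$\mu_0=\mu-\tfrac12\la\mu,\ca_i\ra\alpha_i$$
is constant on $K$-orbits.

The $\BP^1$-bundle $\BP_i(\CF)$ is trivialized off $0_E$. So it defines a vertex
$\sv$ of the Bruhat--Tits tree of $\SL_2(\BC((z)))$. The edges at $\sv$ are the
points of the fiber over $0_E$. Let $\sv_0$ be the vertex of the trivial
$\BP^1$-bundle, and let $\infty$ be the end given by the constant section. A
step towards $\infty$ is an elementary transformation at a point of this
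section, and it lowers the self-intersection of the section by $1$. Any other
step raises it by $1$. Suppose that the path from $\sv_0$ to $\sv$ has $n$
steps, of which $j$ lead away from $\infty$. Then
$$\la\mu,\ca_i\ra=\deg\CL_{\ca_i}=n-2j.$$
For $n\ge1$, the set of such vertices has class $1$ if $j=0$, class
$(q-1)q^{j-1}$ if $0<j<n$, and class $q^n$ if $j=n$.

For $\CF\in\CM'$, Lemma~\ref{L:type}(c) singles out an edge $\epsilon$ at $\sv$.
We have $\CF\in\CM^{(s_i\nu)}$ iff $\epsilon$ points towards $\infty$. The map
$\CF\mapsto(\sv,\epsilon)$ is $K$-equivariant. We list the $K$-orbits of pairs
$(\sv,\epsilon)$, and we count the pairs with the weight $q^{-j}\sy^{n-2j}$,
where $\sy=e^{\alpha_i/2}$. For $n\ge1$ put
$S_n=\sy^n+(1-q^{-1})\sum_{0<j<n}\sy^{n-2j}+\sy^{-n}$.
$$\begin{array}{l|c|c}
\text{orbit}&\text{all pairs}&\text{$\epsilon$ not towards }\infty\\ \hline
n=0&q+1&q\\
n\ge1,\ \epsilon\text{ towards }\sv_0&S_n&\sy^n\\
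n\ge1,\ \epsilon\text{ not towards }\sv_0&qS_n&qS_n-\sy^n
\end{array}$$
The operator $\mathcal D_i$ is linear over the $s_i$-invariants, and
$\mathcal D_i1=1+q^{-1}$, $\mathcal D_i\sy^n=S_n$. So in each row
$\mathcal D_i$ takes the last entry to the middle one.

Partition $\CM'$ according to $\mu_0$ and the orbit of $(\sv,\epsilon)$. Every
nonempty part meets $\CM^{(\nu)}$, so there are finitely many parts. The
stabilizer of a pair in $K$ is connected and prosolvable, so the orbit maps have
local sections. Hence each part is piecewise the product of the orbit and a
fiber $Y$. We may take $Y\subset\CM^{(\nu)}$, so $Y$ is of finite type. The
contributions of this part to $J_\nu+J_{s_i\nu}$ and to $J_\nu$ are the two
entries of the table, multiplied by the $s_i$-invariant factor
$[Y]q^{n/2-|\lambda-\mu_0|}e^{\mu_0}$. This proves the claim.

\subsection{Demazure characters}\label{SS:demazure}
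Write $\nu=y\lambda$ with $y=s_{i_l}\cdots s_{i_1}$ of minimal length. By
\S\ref{SS:base} and \eqref{E:rec},
$$J_\nu=(\mathcal D_{i_l}-1)\cdots(\mathcal D_{i_1}-1)e^\lambda.$$
The element $\mathcal D_ie^\mu$ is supported on the $\alpha_i$-string from $\mu$
to $s_i\mu$. So only weights of $L^\lambda$ occur in $J_\nu$. The coefficients
of $J_\nu$ lie in $\BZ[q^{-1}]$, which gives the bound on the dimension. Their
constant terms count the components of dimension $|\beta|$.

At $q^{-1}=0$ we get $\bar\partial_ye^\lambda$, where $\bar\partial_y$ is the
product of the operators $\partial_i-1$ along a reduced word. We have
$\partial_y=\sum_{y'\le y}\bar\partial_{y'}$, and
$\bar\partial_{y'}e^\lambda=0$ unless $y'$ is minimal in its coset modulo the
stabilizer of $\lambda$. By the Demazure character formula
\cite[Theorem~8.2.9]{Ku}, $\partial_ye^\lambda$ is the character of a Demazure
module, and these modules exhaust $L^\lambda$. Thus
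$\sum_\nu J_\nu|_{q^{-1}=0}=\on{ch}L^\lambda$. This finishes the proof of
Theorem~\ref{T:count}.

\begin{Cor}\label{C:dense}
The space $\oX^{\lambda,\alpha}$ is empty unless $\alpha\in\Lpos$. For
$\alpha\in\Lpos$, gluing in $\CF_\lambda$ identifies $\oZ^\alpha$ with a dense
open subset of $\oX^{\lambda,\alpha}$.
\end{Cor}

\begin{proof}
The first statement follows from \eqref{E:glue} and Theorem~\ref{T:count}. By
\eqref{E:lift}, gluing in $\CF_\lambda$ is a well defined morphism. It is
injective, and both spaces are smooth of dimension $2|\alpha|$, so it is an open
embedding. Since $\CM^\lambda_0=\{\CF_\lambda\}$, the complement is a countable
union of constructible sets of dimension at most
$2|\alpha-\beta|+|\beta|<2|\alpha|$, with $\beta>0$.
\end{proof}

\section{The convolution space}\label{S:space}

\subsection{Affine Zastava}\label{SS:zastava}
We recall the definition of $Z^\alpha$ from \cite[\S\S4,~9]{BFG}, first for
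$r=1$. For $\CF\in\oZ^\alpha$, let $g(z,t)$ be the transition function between
the vertical and horizontal trivializations. Let $\sn(z)$ be the rational map to
the opposite unipotent subgroup $N_-$ that gives the reduction in the vertical
trivialization. The based map of $\CF$ is $z\mapsto g(z,t)\sn(z)$, with $g$
expanded at $t=\infty$.

Let $P_j(z)$ be the monic equations of the preimages of the Schubert divisors.
Their roots are the vertical jumping lines and the poles of $\sn$. Let $Q_0(t)$
be the monic equation of the divisor of horizontal jumping lines. If $v_j$ is
the highest vector of a fundamental representation, then $P_j\cdot g\sn v_j$ is
a polynomial in $z$. These polynomials form the based quasi-map of $\CF$. The
space $Z^\alpha$ is the closure of $\oZ^\alpha$ in the scheme of pairs
consisting of a based quasi-map and a monic polynomial $Q_0$. It is an affine
variety of finite type.

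For $r>1$, the variety $\oZ^\alpha$ is closed in an untwisted open Zastava
space, and $Z^\alpha$ denotes its closure in the untwisted Zastava space; compare
the twisted Uhlenbeck spaces of \cite{BFN}. We use the same functions
$g,\sn,P_j,Q_0$. In all cases $i^\alpha_\beta$ preserves $g$ and $\sn$,
multiplies the $P_j$ by powers of $z$, and multiplies $Q_0$ by a power of $t$.
We put
$$P(z)=z\prod_jP_j(z),\qquad Q(t)=tQ_0(t).$$
The sets $\{P\ne0\}$ and $\{Q\ne0\}$ are understood to contain $z=\infty$ and
$t=\infty$ respectively.

\begin{Lem}\label{L:val}
\begin{enumerate}
\item[(a)] The universal parabolic bundle extends to the complement of
$\{P=Q=0\}$ in $Z^\alpha\times\bS$, and its vertical trivialization extends to
$\{P\ne0\}$.
\item[(b)] Let $R\supset\BC$ be a discrete valuation ring with fraction field
$F$. An $F$-point of $\oZ^\alpha$ extends to an $R$-point of $Z^\alpha$ iff the
parabolic bundle extends to a neighborhood of $\bD_R$ in $\bS_R$.
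\end{enumerate}
\end{Lem}

\begin{proof}
(a) On $\{P\ne0\}$ the quasi-map is a map to the big cell. So $\sn$ and the
Taylor coefficients of $g$ at $t=\infty$ are regular there. For large $m$, the
matrix $Q^mg$ is a polynomial in $t$ of degree at most $m\deg Q$ over
$\oZ^\alpha$, hence also over $Z^\alpha$. Thus $g$ is regular on $\{PQ\ne0\}$.
We use it to glue the trivial bundles on $\{P\ne0\}$ and $\{Q\ne0\}$.

(b) Necessity follows from (a). Suppose that the bundle extends. Then the roots
of $P_j$ and $Q_0$ do not specialize to $\infty$, so these polynomials have
coefficients in $R$. Also $g$ is regular at the point $(\infty,\infty)$ of the
closed fiber, and $\sn$ is regular at $\infty$. So the coordinates of
$P_j\cdot g\sn v_j$, which lie in $F[z]$, have no pole along the closed fiber.
Hence they lie in $R[z]$.
\end{proof}

\subsection{The graph}\label{SS:graph}
Let $\CF$ be the universal bundle on $\oZ^\alpha\times\hS$ given by
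Corollary~\ref{C:dense}. For $w\in\BA^1$, let $C_w\subset U^1$ be the line with
this value of $w$; it has the coordinate $z$. In the vertical trivialization,
the sections of $V_\CF$ on $C_w$ form a $\BC[z]$-lattice in $V[z,P^{-1}]$. Fix
$m$ such that all these lattices lie between $P^mV[z]$ and $P^{-m}V[z]$.
Division with remainder identifies $P^{-m}V[z]/P^mV[z]$ with the fixed space
$V[z]_{<2m\deg P}$. The Pl\"ucker coordinates of the lattice then give a
morphism
$$\psi:\oZ^\alpha\times\BA^1\to\BP(H),$$
where $H$ is an exterior power of this space.

Over the function field of $Z^\alpha$, write $\psi$ as the class of an
$H$-valued polynomial $\Psi(w)$ with coprime components. Let $d$ be its degree.
\emph{We define $X=X^{\lambda,\alpha}$ as the normalization of the closure of
the graph of the rational map}
$$[\Psi]:Z^\alpha\dashrightarrow\BP(H[w]_{\le d}).$$
The projection $\phi:X\to Z^\alpha$ is projective and birational.

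Let $S$ be any normal variety with a birational morphism to $Z^\alpha$. By
Lemma~\ref{L:val}(a), $\CF$ is defined on $S\times\hS$ off codimension $2$.

\begin{Lem}\label{L:graph}
Suppose that $V_\CF$ extends to a neighborhood of $\{s\}\times C_{w_0}$, where
$s\in S$. Then the rational map $S\dashrightarrow X$ is regular at $s$, and
$\Psi_s(w_0)\ne0$.
\end{Lem}

\begin{proof}
The lattices form a flat family near $(s,w_0)$. By density they lie between
$P^mV[z]$ and $P^{-m}V[z]$. So $\psi$ is regular at $(s,w_0)$. Choose a linear
form $l$ on $H$ with $l(\psi(s,w_0))\ne0$. After shrinking $S$, the function
$\Psi/l(\Psi)$ is regular along $S\times\{w_0\}$.

Regard $\Psi$ as a binary form of degree $d$, and write it as a polynomial in
$1/(w-w_0)$. Normalize it so that $l(\Psi)$ is monic of degree $d$. The polar
divisor of $\Psi/l(\Psi)$ in $S\times\BP^1$ misses $S\times\{w_0\}$, so it is
finite over $S$. Its generic fiber is $\{l(\Psi)=0\}$. Hence the coefficients of
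$l(\Psi)$ are integral over $\CO_S$, and so they are regular. Then
$\Psi=l(\Psi)\cdot\Psi/l(\Psi)$ has no pole along a divisor of $S$. Its
coefficients are therefore regular, and $l$ takes the value $1$ on the leading
one.
\end{proof}

Let $\Delta\subset X\times\hS$ be the smallest closed subset off which $\CF$ and
its reduction are defined. Write $\Delta_x\subset\hS$ for its fiber over $x$.

\begin{Prop}\label{P:family}
\begin{enumerate}
\item[(a)] Each $\Delta_x$ is finite and disjoint from $\bD$. Hence
$\CF|_{\{x\}\times(\hS\setminus\Delta_x)}$ extends to a parabolic bundle $\CF_x$
on $\hS$.
\item[(b)] The map $x\mapsto\CF_x$ identifies the open set
$\{x:\Delta_x=\emptyset\}$ with $\oX=\oX^{\lambda,\alpha}$.
\item[(c)] The map $x\mapsto(\CF_x,\Delta_x)$ has finite fibers.
\item[(d)] The point $\phi(x)$ determines the blowdown $\bF_x$ and a finite set
containing $\Delta_x\setminus E$. If $x\in\oX$ and
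$\bF_x\in\oZ^{\alpha-\beta}$, then $\phi(x)=i^\alpha_\beta(\bF_x)$.
\end{enumerate}
\end{Prop}

\begin{proof}
(a) By Lemma~\ref{L:val}(a), $\Delta$ lies in the preimage of $\{P=Q=0\}$. So
$\Delta_x$ misses $\bD$ and is finite off $E$. On the open subset
$\{\Psi(w)\ne0\}$ of $X\times\BA^1$, the map $\psi$ is regular. Its values are
$z$-stable subspaces, since this is a closed condition. They define a flat
family of lattices, that is, a vector bundle extending $V_\CF$ over the
corresponding lines $C_w$. So $\Delta_x\cap U^1$ lies in $\{w\Psi_x(w)=0\}$, and
this set meets $E$ in finitely many points.

(b) Apply Lemma~\ref{L:val}(b) at the generic points of divisors of $\oX$. Since
$Z^\alpha$ is affine, the identity of $\oZ^\alpha$ extends to a morphism
$\oX\to Z^\alpha$. Lemma~\ref{L:graph}, whose proof is \'etale local, lifts it
to $\iota:\oX\to X$. By Lemma~\ref{L:rigid}, $\CF_{\iota(\CF')}\simeq\CF'$. So
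$\iota$ is injective and birational, and it is an open embedding by Zariski's
main theorem. Over its image $\Delta$ is empty. Conversely, where $\Delta$ is
empty the family $\CF$ defines a morphism to $\oX$. This morphism is inverse to
$\iota$ on a dense set, hence everywhere.

(c) Fix $\CF_x$ and $\Delta_x$. The bundle $\CF_x$ determines $g$ and $\sn$. Let
$c\ne0$. Suppose that the line $z=c$ misses $\Delta_x$, that $\CF_x$ is trivial
on it, and that $\sn$ is regular at $c$. These conditions are open in $(x,c)$.
So nearby points of $\oZ^\alpha$ have no roots of $P$ near $c$, and
$P_x(c)\ne0$. Thus the roots of the $P_j$ lie in a fixed finite set. The same
holds for $Q_0$. This leaves finitely many possibilities for $\phi(x)$.

Given $\phi(x)$, the bundle $\CF_x$ determines the rational map
$w\mapsto[\Psi_x(w)]$. By Lemma~\ref{L:graph}, the zeros of $\Psi_x$ are
$w$-coordinates of points of $\Delta_x$. This leaves finitely many possibilities
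for $[\Psi_x]$. Finally, $X$ is finite over $Z^\alpha\times\BP(H[w]_{\le d})$.

(d) The first statement follows from Lemma~\ref{L:val}(a). Over $\oX$, and away
from $z=0$, the preimages of the Schubert divisors are relative Cartier
divisors. They agree with $\{P_j=0\}$ over a dense open set, hence everywhere.
So the polynomials $P_j$ of $\phi(x)$ and of $\bF_x$ differ by powers of $z$.
In the same way their polynomials $Q_0$ differ by a power of $t$. The exponents
are determined by the degrees.
\end{proof}

In particular $\oX^{\lambda,\alpha}$ is of finite type. By (a) and
Lemma~\ref{L:graph}, $X$ does not depend on the choice of $V$ and $m$.

\section{Stratification}\label{S:strata}

\subsection{The strata}
To $x\in X$ we attach a label $\tau=(\lambda',\alpha',m,n,\varepsilon)$. Here
$\CF_x\in\oX^{\lambda',\alpha'}$, with $\lambda'$ taken modulo the center. The
integer $m$ is the number of $\Gamma_r$-orbits in
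$\Delta_x\setminus(\ell\cup o)$. Finally $n=\#(\Delta_x\cap\ell)$ and
$\varepsilon=\#(\Delta_x\cap o)$. Let $X_\tau$ be the set of points with label
$\tau$, and put
$$d(\tau)=2|\alpha'|+2m+n.$$
By Hartogs' theorem over the generic point, the bundles $\CF_x$ form a family
over a dense open subset of any subvariety of $X$. So there are finitely many
nonempty $X_\tau$, they are constructible, and $x\mapsto(\CF_x,\Delta_x)$ is
piecewise algebraic. Proposition~\ref{P:family}(c) gives
\begin{equation}\label{E:upper}
\dim X_\tau\le d(\tau).
\end{equation}

\begin{Thm}\label{T:strata}
Each nonempty $X_\tau$ is a smooth locally closed subvariety of pure dimension
$d(\tau)$. Near a point of $X_\tau$, the space $X$ with its partition is
analytically the product of a ball in $X_\tau$ and a transversal slice.
\end{Thm}

The rest of this section is devoted to the proof.

\subsection{Obstruction classes}
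Let $S\subset X$ be open and affine, and let $U\subset\hS\setminus\bD$ be open.
Put
$$\Omega=(S\times\hS)\setminus\Delta,\qquad
\Omega_U=(S\times U)\setminus\Delta,\qquad\fa=\fa(\CF).$$
For a vector field $\eta$ on $S$, let $\ob(\eta)\in H^1(\Omega,\fa)$ be the
obstruction to lifting $\eta$ to $\CF$ so that the framing and the reduction are
preserved. Over $\oX$ this is the Kodaira--Spencer isomorphism. A vector field
$\theta$ on $S\times U$ tangent to $S\times\ell$ has a similar obstruction
$\ob(\theta)\in H^1(\Omega_U,\fa)$. These classes are $\CO(S)$-linear and
compatible with restriction.

\begin{Lem}\label{L:ob}
\begin{enumerate}
\item[(a)] If $\ob(\theta)=0$, then the flow of $\theta$ preserves
$\Delta\cap(S\times U)$.
\item[(b)] The $\CO(S)$-module $H^1(\Omega,\fa)$ is torsion free.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) A lift of $\theta$ acts on the direct image of $V_\CF$ from $\Omega_U$,
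which is the reflexive extension of $V_\CF$. So $\theta$ preserves the Fitting
ideals of this sheaf. Its flow therefore preserves the locus where the
$G$-bundle is not defined. Off this locus the lift extends by Hartogs' theorem.
Its flow preserves the rational $B$-reduction, and hence the indeterminacy locus
of this reduction. The union of these two loci is $\Delta$.

(b) Let $0\ne s\in\CO(S)$. The kernel of $s$ on $H^1(\Omega,\fa)$ is a quotient
of $H^0(\Omega,\fa/s\fa)$. On the horizontal lines near $t=\infty$, the sheaf
$\fa$ is a sum of copies of $\CO(-1)$. So a section of $\fa/s\fa$ vanishes on an
open set that is dense in every fiber over $S$. Since $\fa$ is locally free and
$\Omega$ is smooth over $S$, the section is zero.
\end{proof}

\begin{Lem}\label{L:extend}
Suppose that $\Delta_x\subset U$ for all $x\in S$. Let $\xi$ be a vector field
on $U$ tangent to $\ell$. Let $\kappa\in H^1(\Omega,\fa)$ restrict to
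$-\ob(\xi)$ on $\Omega_U$. Then $\kappa=\ob(\eta)$ for a vector field $\eta$
on $S$.
\end{Lem}

\begin{proof}
The class $\kappa$ defines a vector field $\eta$ on $S\cap\oX$. If $\eta$ is
regular on $S$, then $\ob(\eta)=\kappa$ by Lemma~\ref{L:ob}(b). Since $S$ is
normal, it suffices to exclude a pole of $\eta$ along a prime divisor
$Y\subset S\setminus\oX$.

Suppose that there is a pole of order $a\ge1$. Shrink $S$ around the generic
point of $Y$. We may assume that $S$ and $Y$ are smooth, that
$Y=S\setminus\oX$ has the equation $s=0$, and that $\eta'=s^a\eta$ is regular
and has no zeros. We may also assume that the bundles $\CF_y$, $y\in Y$, form a
family. By Lemma~\ref{L:ob}(b), $\ob(\eta')=s^a\kappa$.

By Lemma~\ref{L:ob}(a), the flow of $\eta'+s^a\xi$ preserves $\Delta$. The image
of $\Delta$ in $S$ is $Y$, by Proposition~\ref{P:family}(b). So the flow of
$\eta'$ preserves $Y$. Since $s^a\xi$ vanishes over $Y$, the set $\Delta_y$ is
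constant along the trajectories in $Y$.

The class $s^a\kappa$ restricts to zero over $Y$. So $\eta'|_Y$ lifts to the
family $\CF_y$ off $\Delta$, and then everywhere by Hartogs' theorem. Hence the
isomorphism class of $\CF_y$ is also constant along the trajectories. As $\eta'$
has no zeros, this contradicts Proposition~\ref{P:family}(c).
\end{proof}

\subsection{Construction of vector fields}\label{SS:fields}
Fix $x\in X_\tau$. Choose an invariant effective divisor $C$ that contains
$\bD$, misses $\Delta_x\cup o$, and is ample on the coarse space of $\hS$. Put
$U=\hS\setminus C$. Choose an affine neighborhood $S$ of $x$ such that
$S\times C$ misses $\Delta$.

The coarse space of $U$ is affine. So there are $2m+n$ vector fields $\xi_j$ on
$U$, tangent to $\ell$ and vanishing at $o$, whose restrictions to $\Delta_x$
are linearly independent. We have
$H^1(\Omega_U,\fa)=\varinjlim_bH^1(\Omega,\fa(bC))$. Take $b$ so large that all
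the classes $\ob(\xi_j)$ come from $H^1(\Omega,\fa(bC))$, and that
$H^1(\hS,\fa(\CF_x)(bC))=0$.

The sheaf $\fq=\fa(bC)/\fa$ is flat over $S$, and its support $S\times C$ is
proper over $S$. By \eqref{E:vanish} and the choice of $b$, we have
$H^1(\fq_x)=0$, and the connecting map
$H^0(\fq_x)\to H^1(\hS,\fa(\CF_x))$ is surjective. By cohomology and base
change we may shrink $S$ so that $H^1(\fq)=0$ and $H^0(\fq)\to H^0(\fq_x)$ is
surjective. We obtain an exact sequence
$$H^0(\fq)\to H^1(\Omega,\fa)\to H^1(\Omega,\fa(bC))\to0.$$

By exactness on the right, each $-\ob(\xi_j)$ extends to a class on $\Omega$.
The image of $H^0(\fq)$ contains $2|\alpha'|$ classes whose restrictions to the
fiber over $x$ form a basis of $H^1(\hS,\fa(\CF_x))$. These classes vanish on
$\Omega_U$, and we pair them with $\xi=0$. By Lemma~\ref{L:extend} we get
$d(\tau)$ pairs $(\eta,\xi)$ such that $\eta+\xi$ lifts to $\CF$ over
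$\Omega_U$.

\subsection{Local triviality}
\emph{The fields $\eta$ are linearly independent at $x$.} Let $(\eta,\xi)$ be a
linear combination of our pairs with $\eta(x)=0$. By Lemma~\ref{L:ob}(a), the
flow of $\xi$ preserves the finite set $\Delta_x$. So $\xi$ vanishes on
$\Delta_x$, and the coefficients of the first $2m+n$ pairs are zero. Next,
$\ob(\eta)$ restricts to zero in $H^1(\hS\setminus\Delta_x,\fa(\CF_x))$. The
space $H^1(\hS,\fa(\CF_x))$ injects into this group, because $\Delta_x$ has
codimension $2$. So the other coefficients are zero too.

\emph{Their flows preserve the labels.} Let $y(c)$ be a trajectory of $\eta$ in
$S$. By Lemma~\ref{L:ob}(a), $\Delta_{y(c)}$ is obtained from $\Delta_{y(0)}$ by
the flow of $\xi$. So $m$, $n$ and $\varepsilon$ are constant. The lifted flow
identifies the bundles $\CF_{y(c)}$ on punctured neighborhoods of the points of
$\Delta_{y(c)}$. So these bundles form a holomorphic family on all of $\hS$, and
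their type and degree are constant.

Let $X'\ni x$ be the zero locus of $d(\tau)$ regular functions whose
differentials at $x$ are dual to our fields. The composition of the flows
identifies a neighborhood of $x$ with the product of a ball of dimension
$d(\tau)$ and a neighborhood of $x$ in $X'$. This is Rossi's lemma on vector
fields on a complex space; see \cite[\S2.12]{Fi}. Since the flows preserve the
labels, each $X_{\tau'}$ becomes the product of the ball and
$X_{\tau'}\cap X'$. By \eqref{E:upper}, $x$ is isolated in the constructible set
$X_\tau\cap X'$. So $X_\tau$ coincides with the ball near $x$. This finishes the
proof of Theorem~\ref{T:strata}.

\section{The direct image}\label{S:image}

\begin{Prop}\label{P:semismall}
For every $\tau$ we have $\dim(X_\tau\times_{Z^\alpha}X_\tau)\le d(\tau)$.
\end{Prop}

\begin{proof}
Consider pairs $x,x'\in X_\tau$ with $\phi(x)=\phi(x')$. By
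Proposition~\ref{P:family}(c) it suffices to count the parameters in
$(\CF_x,\CF_{x'},\Delta_x,\Delta_{x'})$. The two bundles have the same blowdown,
say of degree $\alpha'-\beta$. By \eqref{E:glue} and Theorem~\ref{T:count}, they
depend on at most $2|\alpha'-\beta|+2|\beta|=2|\alpha'|$ parameters.

Let $e$ and $e'$ be the numbers of orbits of $\Delta_x$ and $\Delta_{x'}$ on
$E\setminus\{0_E,o\}$. By symmetry we may assume that $e'\le e$. The set
$\Delta_x$ depends on at most $2m-e+n$ parameters. Given $x$, the set
$\Delta_{x'}$ depends on at most $e'$ parameters, by
Proposition~\ref{P:family}(d). The total is at most $d(\tau)$.
\end{proof}

\subsection{Semismallness}
Choose a stratification of $Z^\alpha$ by smooth connected strata, over each of
which $\phi$ is a locally trivial stratified fibration \cite{Ve}. We may assume
that the sets $i^\alpha_\beta(\oZ^{\alpha-\beta})$ are unions of strata. Let $Y$
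be a stratum, let $y\in Y$, and put $F=\phi^{-1}(y)$.
Proposition~\ref{P:semismall} and Theorem~\ref{T:strata} give
\begin{equation}\label{E:ss}
2\dim(F\cap X_\tau)\le\dim X_\tau-\dim Y
\end{equation}
whenever $F$ meets $X_\tau$. This proves Theorem~\ref{T:main}(a). By the
decomposition theorem, $\phi_*\IC(X)$ is a semisimple perverse sheaf. Its
summand with support $\overline Y$ is the IC sheaf of the local system on $Y$
with fiber $H^j(F,\IC(X))$, where $j=-\dim Y$.

\subsection{Multiplicities}
Put $\mathring F=F\cap\oX$ and $\partial F=F\setminus\oX$. Put
$c=j+2|\alpha|$. We have an exact sequence
$$H^{j-1}(\partial F,\IC(X))\to H^c_{\rm c}(\mathring F,\BQ)\to
H^j(F,\IC(X))\to H^j(\partial F,\IC(X)).$$
By Theorem~\ref{T:strata}, the cohomology sheaves of $\IC(X)$ are locally
constant on each $X_\tau$. So on a boundary stratum they vanish in degrees
$\ge-\dim X_\tau$. By \eqref{E:ss}, the last term of the sequence is zero.

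The first arrow is zero for reasons of weight \cite{Sa}. Indeed, $\IC(X)$ is
pure of weight $2|\alpha|$ and $\partial F$ is compact, so the first term has
weights $\le c-1$. By \eqref{E:ss} we have $2\dim\mathring F\le c$, so the
second term is pure of weight $c$. We conclude that $H^j(F,\IC(X))$ has a basis
given by the components of $\mathring F$ of dimension $c/2$.

By Proposition~\ref{P:family}(d) and \eqref{E:glue}, $\mathring F$ is empty
unless $Y\subset i^\alpha_\beta(\oZ^{\alpha-\beta})$ for some $\beta$, and in
that case $\mathring F\simeq\CM^\lambda_\beta$. Then $c/2\ge|\beta|$, with
equality only if $Y$ is dense in $i^\alpha_\beta(\oZ^{\alpha-\beta})$. By
Theorem~\ref{T:count}, only these dense strata contribute, and their local
systems have rank $\dim L^\lambda(\lambda-\beta)$.

It remains to see that the local systems are trivial. Consider the open subset
of $\oZ^{\alpha-\beta}$ where all $P_j(0)\ne0$; it is nonempty by translation in
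$z$. Over it the vertical trivialization, corrected by $\sn$, trivializes the
universal parabolic bundle near the origin. So \eqref{E:glue} identifies the
family of the varieties $\mathring F$ piecewise with a product, and the
monodromy on their components is trivial. This proves Theorem~\ref{T:main}(b).

\section{Comparison with the quiver construction}\label{S:quiver}

\subsection{The quiver varieties}\label{SS:quiver}
Now let $r=1$ and $G\subset\SL(V)=\SL(N)$. Choose a complete flag in $V$
stabilized by $B$. Let $\widehat\BP{}^2$ be the blowup of $\BP^2$ at the origin,
with affine coordinates $z_1,z_2$. The substitution $z=z_1$, $t=z_2^k$ turns
$V_\CF$, for $\CF\in\oX$, into a $\Gamma_k$-equivariant parabolic vector bundle
on $\widehat\BP{}^2$, framed along the line $\ell_\infty$ at infinity. Here one
passes from $\BP^1\times\BP^1$ to $\BP^2$ by blowing up $(\infty,\infty)$ and
contracting the two lines at infinity. This gives an equivalence between
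families of framed bundles defined near infinity \cite[\S4]{BFG}.

We use the following facts from \cite[\S\S3,~4,~5.1]{BF3}.
\begin{enumerate}
\item[(i)] The quiver variety $\widehat{\mathfrak M}{}^k$ that contains the
image of $\oX$ is a component of the $\Gamma_k$-fixed locus in the fine moduli
space of framed torsion free parabolic sheaves $\CE$ on $\widehat\BP{}^2$. These
are the framed torsion free sheaves on the $N$-th root stack along $\ell$
(Kuznetsov's Theorem~3.4 and \S4.6 there).
\item[(ii)] There is a projective morphism
$\varpi:\widehat{\mathfrak M}{}^k\to\widehat{\mathfrak Z}{}^k$ to the GIT
quotient for the stability parameter $\zeta^\bullet$. It is injective on the
locally free sheaves. The space $\GZ^{\lambda,\alpha}$ is the closure of the
image of $\oX$ in $\widehat{\mathfrak Z}{}^k$.
\item[(iii)] By the definition of $\zeta^\bullet$, an ample line bundle on
$\widehat{\mathfrak Z}{}^k$ pulls back to a nonzero power of
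$\CL=\det V_0\otimes\det V_N^{-1}$. Here $V_0=H^1(\CE'(-\ell_\infty))$ and
$V_N=H^1(\CE'(C-\ell_\infty))$, where $C$ is a general fiber of the ruling of
$\widehat\BP{}^2$, and $\CE'$ is a twist of $\CE$ along $\ell$ (\S3.8 there).
\end{enumerate}
Thus $\CL=\det R\Gamma(C,\CE|_C(-1))$ wherever $\CE$ is locally free along $C$.

\subsection{Proof of Theorem~\ref{T:main}(c)}
Let $\widetilde X$ be the normalization of the closure of the image of $\oX$ in
$\widehat{\mathfrak M}{}^k$. We show that $X$ and $\GZ^{\lambda,\alpha}$ are
obtained from $\widetilde X$ by contracting the same curves. The use of a
determinant line bundle for this purpose goes back to J.~Li \cite{Li}.

Let $R$ and $F$ be as in Lemma~\ref{L:val}(b). We claim that an $F$-point of
$\oZ^\alpha$ extends to an $R$-point of $Z^\alpha$ iff it extends to an
$R$-point of $\widehat{\mathfrak M}{}^k$.

Suppose that it extends to $Z^\alpha$. By Lemma~\ref{L:val}(a), the vector
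bundle on the root stack over $R$ is defined near infinity and off codimension
$2$. Its reflexive extension is flat over $R$, with torsion free closed fiber.
This gives an $R$-point of $\widehat{\mathfrak M}{}^k$. Conversely, an $R$-point
of $\widehat{\mathfrak M}{}^k$ gives a family of parabolic vector bundles near
infinity. Its vertical and horizontal trivializations show that the roots of
$P_j$ and $Q_0$ do not specialize to $\infty$. They also show that $\sn(z)$ and
$g(z,z_2^k)$, hence $g(z,t)$, are regular at infinity on the closed fiber. This
is all that was used in the proof of Lemma~\ref{L:val}(b), so the claim follows.

Since $\widetilde X$ is normal and $Z^\alpha$ is affine, one implication of the
claim gives a morphism $\widetilde X\to Z^\alpha$. The other implication shows
that it is proper. A torsion free sheaf is locally free along a general fiber of
the ruling. So Lemma~\ref{L:graph} gives a proper birational morphism
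$\widetilde X\to X$.

Choose $C$ so general that $\CE$ is locally free along $C$ over an open set
$\widetilde X'\subset\widetilde X$ whose complement has codimension $\ge2$. The
affine part of $C$ maps isomorphically onto a line $C_{w_0}$. Over
$\widetilde X'$, the bundle $\CE|_C$ contains the constant family
$P^mV\otimes\CO_C$. The quotient is the subspace that defines $\psi(\cdot,w_0)$.
Since $\Psi(w_0)\ne0$ on $\widetilde X'$, we get
$$\CL\simeq\psi(\cdot,w_0)^*\CO(-1)\simeq[\Psi]^*\CO(-1)$$
on $\widetilde X'$. By normality, the outer terms are isomorphic on
$\widetilde X$.

The bundle $[\Psi]^*\CO(1)$ is ample on $X$. So a complete curve in
$\widetilde X$ is contracted in $X$ iff $\CL$ has degree $0$ on it, that is, iff
it is contracted by $\varpi$. Two projective birational morphisms to normal
varieties that contract the same curves have isomorphic targets. Hence $X$ is
the normalization of $\GZ^{\lambda,\alpha}$. \qed

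\subsection{The conjectures}\label{SS:conj}
Let $\mu=\lambda-\alpha=(k,0,0)$. The space
$\on{Bun}^\lambda_{G,\mu}(\BA^2/\Gamma_k)$ consists of bundles on $\hS$ that are
trivial along $\ell$ and have the same fiber at $o$ as $\CF_\lambda$. It has
dimension $2|\lambda-\mu|$ \cite[\S4]{BF1}. By \eqref{E:degree} it is open in
$\oX^{\lambda,\alpha}$, so our labels agree with those of \cite[\S5.1]{BF3}.

The morphisms $\Pi^k$ and $\phi$ of \cite{BF3} take a bundle to its blowdown,
with a defect added at the origin. So they agree with our $\phi$ on the dense
subset $\oZ^\alpha$, and hence on the normalization. Now apply
Theorem~\ref{T:main} to the adjoint group and $V=\fg$. This gives
\cite[Conjecture~5.2]{BF3}. For $G=\SL(N)$ and $V=\BC^N$ it gives
\cite[Conjecture~4.10]{BF3}, where a good component is understood as the closure
of its locally free locus.

\subsection{Repellents}
We keep $\mu=(k,0,0)$ and use the following objects of \cite[\S5.3]{BF3}. The
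Uhlenbeck space $\overline{\mathcal W}{}^\lambda_\mu$ of $U^2$ is open in
$\GZ^{\lambda,\alpha}$. Its preimage in $\widetilde X$ consists of the parabolic
sheaves that are locally free and trivial along $\ell$. Its vertex is the
trivial bundle with all the defect at $o$. The one-parameter subgroup $\rho(c)$
moves the points of the surface by $t\mapsto c^ht$, where $h$ is the Coxeter
number, and it acts on a root vector of height $a$ by $c^{-a}$. The repellent
$\mathfrak T^e_\mu$ is the set of points of
$\overline{\mathcal W}{}^\lambda_\mu$ that tend to the vertex as $c\to\infty$.

\begin{Prop}\label{P:repel}
$\mathfrak T^e_\mu=\phi^{-1}(i^\alpha_\alpha(0))\cap
\overline{\mathcal W}{}^\lambda_\mu$.
\end{Prop}

\begin{proof}
The inclusion $\subset$ is \cite[Proposition~5.4]{BF3}. Take a point of the
right-hand side, lift it to $\CE\in\widetilde X$, and let $x\in X$ be the image
of $\CE$. Then $\CF_x\in\CM$. The central fiber in $\widetilde X$ is projective.
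So the orbit of $\CE$ extends to a flat family $\CE_s$, where
$s=c^{-1}\in\BA^1$. (To act on $\widehat\BP{}^2$ one extracts a $k$-th root of
$s$; this does not affect the argument.)

On $U^1$, the bundle $\CF_x$ is given by a map $f(w)$ to the affine Grassmannian
$G((z))/G[[z]]$. Its reduction along $\ell$ has degree zero. So $f(0)$ is the
class of some $n\in N_+((z))$, where $N_+$ is the unipotent radical of $B$. For
$w$ near $0$, the point $f(w)$ is then the class of $n\,\gamma(w)$, with
$\gamma(w)\in G[z^{-1}]$ and $\gamma(0)=1$. The translate of $\CF_x$ by
$\rho(s^{-1})$ is given by
$$\bar\rho(s)\,n\,\gamma(s^hw)\,\bar\rho(s)^{-1},$$
where $\bar\rho$ is the half-sum of the positive coroots of $G$. All roots of
$G$ have height greater than $-h$. So this expression is regular at $s=0$, with
value $1$. Thus the translates of $\CF_x$ extend to a family of parabolic
bundles near $\{0\}\times\ell$, which is trivial at $s=0$ compatibly with the
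trivialization off $E$.

As $s\to0$, the singular points of $\CE_s$ move away from $\ell$. So near
$\{0\}\times\ell$ the family $\CE_s$ is locally free off finitely many points.
It is flat with torsion free fibers, so it is reflexive there. It agrees with
the above locally free family off codimension $2$, hence everywhere near
$\{0\}\times\ell$. Therefore $\CE_0$ is locally free and trivial along $\ell$,
and its double dual is trivial. Its singular points are fixed by $\rho$ and lie
off $\ell$, so they lie over $o$. Hence $\CE_0$ maps to the vertex.
\end{proof}

\end{document}
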